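\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{example}[thm]{Example}

\newcommand{\g}{{\mathfrak g}}
\newcommand{\h}{{\mathfrak h}}
\newcommand{\n}{{\mathfrak n}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\bp}{{\mathbf p}}
\newcommand{\bq}{{\mathbf q}}
\newcommand{\sx}{{\mathsf x}}
\newcommand{\sy}{{\mathsf y}}
\newcommand{\al}{\alpha}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\pr}{\operatorname{pr}}
\numberwithin{equation}{section}

\begin{document}

\title{A Shapiro--Shapiro theorem without symmetrizability}
\author{Claude}
\date{Autonomous unpublished manuscript}

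\begin{abstract}
In this paper we prove a reality theorem for the Gaudin Bethe equations of an arbitrary generalized Cartan matrix. In the non-symmetrizable case these equations have no master function, and the usual Gaudin Hamiltonians are not defined. We show that, for real marked points and a regular real twist, every solution is nevertheless simple and invariant under complex conjugation. The same holds for every isolated solution at an arbitrary real twist, including zero. The proof rests on a determinant formula for scalar products of Bethe vectors and on a non-vanishing theorem. It also bounds the number of solutions, and we show that the bound is attained at large coupling.
\end{abstract}

\maketitle

\section{Introduction}

The conjecture of B. and M. Shapiro says that a space of polynomials whose Wronskian has only real roots has a real basis. It was proved by Eremenko and Gabrielov in dimension two \cite{EG}, and by Mukhin, Tarasov and Varchenko in general \cite{MTV}, with an extension to quasi-exponentials in \cite{MTV2}. It amounts to the statement that solutions of the Bethe equations of the $\mathfrak{sl}_{r+1}$ Gaudin model are invariant under complex conjugation. In \cite[Appendix B]{MTV} this invariance is conjectured for the critical points of more general master functions, and proved in types $A$, $B$, $C$. For the spectrum of the Gaudin model of an arbitrary simple Lie algebra, see \cite{FFRy,Ry}.

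The Bethe equations make sense for every generalized Cartan matrix, and Frenkel \cite{Fr} studied them in this generality. The method of \cite{MTV} does not extend so far. It deduces reality from the self-adjointness of the Gaudin Hamiltonians, and these are built from an invariant bilinear form, which exists only in the symmetrizable case. For a non-symmetrizable matrix the equations are not even the critical point equations of a master function. They describe particles whose mutual forces violate the law of action and reaction. To our knowledge it was not known whether reality survives in this setting. We show that it does.

Let us write down the equations and state the results. Let $C$ be a generalized Cartan matrix, let $\lambda_1,\dots,\lambda_n$ be dominant integral weights, and let $z_1,\dots,z_n$ be distinct real numbers. Each complex unknown $t_a$ carries a color $c(a)$, which is a node of the Dynkin diagram. The equations are
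\begin{equation}\label{bethe}
\sum_{s=1}^n\frac{\lambda_s(h_{c(a)})}{t_a-z_s}-\sum_{b\ne a}\frac{C_{c(a),c(b)}}{t_a-t_b}=\chi_{c(a)},
\end{equation}
where the real vector $\chi=(\chi_i)$ is called the twist. A solution is {\it self-conjugate} if each polynomial $y_i(x)=\prod_{c(a)=i}(x-t_a)$ is real. It is {\it simple} if the Jacobian of the system does not vanish there.

Our main result (Theorem \ref{main}) is that {\it every solution is self-conjugate and simple} when all $\chi_i$ are positive, and more generally when $\chi$ lies outside an explicit algebraic hypersurface. Up to permutations, the number of solutions is at most the dimension of the corresponding weight space of $L(\lambda_1)\otimes\cdots\otimes L(\lambda_n)$. This bound is attained at large coupling (Theorem \ref{count}). For an arbitrary real twist, and in particular for $\chi=0$, every isolated solution is self-conjugate and simple (Theorem \ref{isolated}), and all solutions are isolated if the highest weights are large enough (Theorem \ref{large}). We do not decide whether non-isolated solutions can occur at $\chi=0$ when the total weight is dominant. The point of all these statements is that $C$ need not be symmetrizable, and we claim no priority in the symmetrizable case.

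The proof uses no Hamiltonians. To a solution $t$ one attaches the Bethe vector $B(t)$, a sum over paths of non-independent monomials with factorized coefficients. We expand the scalar product of two such vectors as a sum over directed forests, and evaluate it as a sum of determinants of non-symmetric matrices (Theorem \ref{detthm}). For inequivalent solutions each of these matrices has a visible null vector, so the two Bethe vectors are orthogonal. If $t$ were not self-conjugate, $B(t)$ would therefore have Hermitian norm zero. We exclude this by proving that $B(t)\ne0$ (Theorem \ref{nonvan}). For this we embed $B(t)$ in a family of vectors that is equivariant for the coadjoint action of the positive nilpotent subalgebra.

Several ingredients have precedents. The formula for $B(t)$ is the weight function of Schechtman and Varchenko \cite{SV}, and Lemma \ref{eB} is standard in the symmetrizable case \cite{FFR,RV}. In that case the norm of a Bethe vector is the Hessian of the master function \cite{MVnorm,Va}. For symmetric couplings, Cachazo, He and Yuan \cite{CHY} proved the orthogonality of solutions of the scattering equations by exhibiting an extra null vector of a similar matrix. Tree expansions of the corresponding bilinear form are also known, see \cite[\S2]{AK}. We organize the computations by inserting one step into a path and telescoping, as Di Francesco, Kedem and Turmunkh do for Whittaker vectors \cite{DKT}. Moving a regular Cartan element by the unipotent group until it acquires a principal nilpotent part is familiar from Kostant's work on the Toda lattice \cite{Ko}. Finally, positivity of the Shapovalov form without symmetrizability is a recent result \cite[Proposition 4.2]{NS}. We include a short proof, since we need a by-product of it.

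Section 2 fixes the notation and treats positivity. Section 3 contains the path sums and the determinant formula. In Section 4 we prove the non-vanishing and reality theorems for a regular twist, and give examples. Section 5 deals with an arbitrary twist, and Section 6 with the number of solutions. Section 7 collects the questions that remain.

\section{Notations and Definitions}

\subsection{Roots, weights and modules}
Let $I=\{1,\dots,r\}$ and let $C=(C_{ij})$ be a generalized Cartan matrix. Thus $C_{ii}=2$, the other entries are non-positive integers, and $C_{ij}=0$ if and only if $C_{ji}=0$. Consider the Lie algebra with generators $e_i,f_i,h_i$ and relations
\begin{equation}\label{rel}
[h_i,h_j]=0,\quad [e_i,f_j]=\delta_{ij}h_i,\quad [h_i,e_j]=C_{ij}e_j,\quad [h_i,f_j]=-C_{ij}f_j .
\end{equation}
It is graded by $\bigoplus_i\Z\al_i$. The (derived) Kac--Moody algebra $\g=\n_-\oplus\h\oplus\n_+$ is its quotient by the largest graded ideal that meets $\h=\bigoplus_i\C h_i$ trivially. Its graded components $\g_\gamma$ are finite-dimensional. We use two standard facts \cite[\S\S1.5, 3.3]{Kac}: an element of $\n_-$ commuting with all the $e_i$ is zero, and $[f_i,f_j]=0$ if $C_{ij}=0$.

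A weight $\lambda\in\h^*$ is dominant integral if $\lambda(h_i)\in\Z_{\ge0}$ for all $i$. The fundamental weights are given by $\omega_i(h_j)=\delta_{ij}$. We write $L(\lambda)$ for the graded irreducible module with highest weight vector $v_\lambda$. Its Shapovalov form is the symmetric bilinear form with $S(v_\lambda,v_\lambda)=1$ and $S(f_iv,v')=S(v,e_iv')$. The monomials in the $f_i$ applied to $v_\lambda$ span a real form of $L(\lambda)$, and $v\mapsto\bar v$ denotes the corresponding conjugation.

We fix dominant integral weights $\lambda_1,\dots,\lambda_n$, with $n\ge1$, and an element $\beta=\sum_i l_i\al_i$ with $l_i\in\Z_{\ge0}$ and $l=\sum_il_i\geq1$. Let
$$V=L(\lambda_1)\otimes\cdots\otimes L(\lambda_n),$$
with the product form $S$, and let $V_\beta$ be its component of degree $-\beta$.

\subsection{Positivity}
Part (1) of the following statement is \cite[Proposition 4.2]{NS}.

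\begin{prop}\label{pos}
Let $\lambda$ be dominant integral.
\begin{enumerate}
\item $S(v,\bar v)>0$ for every non-zero $v\in L(\lambda)$.
\item There is a linear map $\pr:L(\lambda)\to\C[\zeta_1,\dots,\zeta_r]/(\zeta_i^{\lambda(h_i)+1})_{i\in I}$ with $\pr(v_\lambda)=1$ and $\pr(f_iv)=\zeta_i\pr(v)$.
\end{enumerate}
\end{prop}

\begin{proof}
For each $k\in I$ we grow a colored tree from a root $o_k$ of color $k$. We require that each vertex of color $j$ have exactly $-C_{ij}$ neighbors of each color $i\ne j$, and none of color $j$. This can be done one generation at a time. Indeed, if a vertex of color $j$ has a parent of color $i$, then $C_{ji}\ne0$, so $C_{ij}\ne0$, and the parent can be counted among its neighbors of color $i$. Let $\Gamma$ be the disjoint union of these $r$ trees.

The locally finite graph $\Gamma$ defines a simply laced Kac--Moody algebra with generators $e_\sx,f_\sx,h_\sx$. Let $\widetilde L$ be its irreducible module whose highest weight equals $\lambda(h_k)$ on $h_{o_k}$ and zero on the other $h_\sx$. It is the union of the corresponding modules for finite subgraphs. Hence its Shapovalov form is positive definite on the real form, by \cite[Theorem 11.7]{Kac}.

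A homogeneous vector $v\in\widetilde L$ is killed by $e_\sx$ and $h_\sx$ for all but finitely many $\sx$. For these $\sx$ the vector $f_\sx v$ has norm zero, so it vanishes too. We may therefore define on $\widetilde L$ the sums
$$e_i=\sum e_\sx,\qquad f_i=\sum f_\sx,\qquad h_i=\sum h_\sx$$
over the vertices of color $i$. If $\sy$ has color $j$, the construction of $\Gamma$ gives $[h_i,e_\sy]=C_{ij}e_\sy$ and $[h_i,f_\sy]=-C_{ij}f_\sy$. So the relations \eqref{rel} hold, and $e_i$ is adjoint to $f_i$. The highest weight vector generates under these operators a module of highest weight $\lambda$ with a positive definite contravariant form. A proper graded submodule is orthogonal to the generator, hence to everything, and is zero. This module is thus $L(\lambda)$, which proves (1).

For (2), divide $\widetilde L$ by the sum of the components whose degree involves a vertex other than the roots $o_k$. This sum is stable under all the $f_\sx$. The roots are pairwise non-adjacent, so the quotient has the basis $\prod_kf_{o_k}^{j_k}v_\lambda$ with $0\le j_k\le\lambda(h_k)$. On it, $f_k$ acts as $f_{o_k}$.
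\end{proof}

We identify a twist $(\chi_i)$ with the element $\chi\in\h^*$ such that $\chi(h_i)=\chi_i$.

\begin{defn}
A twist $\chi$ is regular if the pairing $(e,f)\mapsto\chi([e,f])$ between $\g_\gamma$ and $\g_{-\gamma}$ is non-degenerate for every $\gamma$ with $0<\gamma\le\beta$.
\end{defn}

\begin{lemma}\label{reg}
If $\chi_i>0$ for all $i$, then $\chi$ is regular. Consequently, the regular twists form the complement of an algebraic hypersurface, and the real ones are dense in $\R^r$.
\end{lemma}

\begin{proof}
Let $f\in\g_{-\gamma}$ be real, and let $f^*\in\g_\gamma$ be its image under the anti-involution exchanging $e_i$ and $f_i$. Then
$$\chi([f^*,f])=\sum_i\chi_i\,S(fv_{\omega_i},fv_{\omega_i}).$$
By Proposition \ref{pos} this is positive unless $f$ kills every $v_{\omega_i}$. Suppose that some non-zero homogeneous $f\in\n_-$ does so, and take one of minimal height. It is not a multiple of a generator, since $f_jv_{\omega_j}\ne0$. So each $[e_j,f]$ lies in $\n_-$ and kills every $v_{\omega_i}$. By minimality $[e_j,f]=0$ for all $j$, whence $f=0$, a contradiction. The pairing is therefore positive definite, and its determinant is a non-zero polynomial in $\chi$.
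\end{proof}

\subsection{The Bethe equations}
Let $\cA=\{1,\dots,l\}$ be a set of labels, with a coloring $c:\cA\to I$ that takes the value $i$ exactly $l_i$ times. We abbreviate $f_{c(a)}$ to $f_a$ for a label $a$. Let $\Sigma$ be the group of color-preserving permutations of $\cA$.

The marked points $z_1,\dots,z_n$ are distinct. To treat them on the same footing as the unknowns, we introduce symbols $\cM=\{\hat1,\dots,\hat n\}$, fixed by $\Sigma$, and set $t_{\hat s}=z_s$. For $a\in\cA$ define the couplings
$$w_{ab}=-C_{c(a),c(b)}\quad(b\in\cA\setminus a),\qquad w_{a\hat s}=\lambda_s(h_{c(a)}).$$
Throughout, a term whose coefficient $w_{ab}$ is zero is omitted. The equations \eqref{bethe} become $F_a(t)=0$, where
\begin{equation}\label{Fa}
F_a(t)=\sum_{b\in(\cA\setminus a)\cup\cM}\frac{w_{ab}}{t_a-t_b}-\chi_{c(a)} .
\end{equation}
By a {\it solution} we mean a common zero of the $F_a$ in the domain
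$$\Omega=\{t\in\C^l:\ t_a\ne t_b\ \text{whenever}\ w_{ab}\ne0\}.$$
The group $\Sigma$ acts freely on $\Omega$ and permutes the solutions. A solution $t$ is self-conjugate if $\bar t$ lies in its orbit. It is simple if
$$J(t):=\det\left(-\frac{\partial F_a}{\partial t_b}\right)_{a,b\in\cA}\ne0 .$$

\section{Path sums and scalar products of Bethe vectors}

In this section the $z_s$ and $\chi$ may be complex.

\subsection{Paths and forests}

\begin{defn}
A path $\bp$ on a subset $T\subset\cA$ consists of $n$ strands. The $s$-th strand is a sequence $(\hat s,a_1,\dots,a_k)$ with $k\ge0$, and every label of $T$ occurs exactly once in $\bp$. We write $b\prec_\bp a$ if $b$ comes before $a$ on the same strand.
\end{defn}

The strand $(\hat s,a_1,\dots,a_k)$ determines the vector $f_{a_k}\cdots f_{a_1}v_{\lambda_s}$, and $|\bp\rangle\in V$ is the tensor product of these $n$ vectors. The weight of the path is
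$$\wt_t(\bp)=\prod_{a\in T}\frac1{t_a-t_{a^-}},$$
where $a^-$ is the immediate predecessor of $a$.

\begin{lemma}\label{insert}
Let $\bp$ be a path on $T\setminus a$, and let $b\in(T\setminus a)\cup\cM$. The weights of the paths obtained by inserting $a$ anywhere after $b$ on the strand of $b$ add up to $\wt_t(\bp)/(t_a-t_b)$.
\end{lemma}

\begin{proof}
Inserting $a$ between consecutive entries $b'$ and $b''$ multiplies the weight by
$$\frac{t_{b''}-t_{b'}}{(t_a-t_{b'})(t_{b''}-t_a)}=\frac1{t_a-t_{b'}}-\frac1{t_a-t_{b''}} .$$
Inserting it after the last entry $b'$ multiplies the weight by $1/(t_a-t_{b'})$. The sum telescopes.
\end{proof}

A {\it forest} on $T$ is a map $\varphi:T\to T\cup\cM$ without cycles or fixed points. A path $\bp$ is {\it compatible} with $\varphi$ if $\varphi(a)\prec_\bp a$ for all $a\in T$.

\begin{lemma}\label{forest}
For every forest $\varphi$ on $T$,
$$\sum_{\bp\ \mathrm{compatible\ with}\ \varphi}\wt_t(\bp)=\prod_{a\in T}\frac1{t_a-t_{\varphi(a)}} .$$
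\end{lemma}

\begin{proof}
If $T$ is not empty, choose $a\in T$ outside the image of $\varphi$. A compatible path on $T$ is a compatible path on $T\setminus a$ with $a$ inserted anywhere after $\varphi(a)$. Apply Lemma \ref{insert} and induction.
\end{proof}

\subsection{Bethe vectors}

\begin{defn}
For $T\subset\cA$ let $B_T(t)=\sum_\bp\wt_t(\bp)\,|\bp\rangle$, the sum being over all paths on $T$. The Bethe vector is $B(t)=B_\cA(t)\in V_\beta$.
\end{defn}

Thus $B_\emptyset=v_{\lambda_1}\otimes\cdots\otimes v_{\lambda_n}$, and $B(t)$ is $\Sigma$-invariant.

\begin{lemma}\label{eB}
The function $B_T$ is regular on $\Omega$, and
\begin{equation}\label{eBeq}
e_iB_T=\sum_{a\in T,\ c(a)=i}\ \Big(\sum_{b\in(T\setminus a)\cup\cM}\frac{w_{ab}}{t_a-t_b}\Big)B_{T\setminus a}.
\end{equation}
\end{lemma}

\begin{proof}
The function $B_T$ has at most simple poles, along the hyperplanes $t_a=t_b$. For two labels $a,b$, the residue comes from the paths in which they are adjacent. Exchanging $a$ and $b$ in such a path changes the sign of the residue of its weight. So the residue of $B_T$ is a combination of vectors containing the factor $[f_a,f_b]$, which vanishes if $w_{ab}=0$. For $b=\hat s$, the residue is a combination of vectors containing $f_av_{\lambda_s}$, which again vanishes if $w_{ab}=0$. This proves regularity.

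The relations \eqref{rel} give
\begin{equation}\label{epath}
e_i|\bp\rangle=\sum_{a\in T,\ c(a)=i}\Big(\sum_{b\prec_\bp a}w_{ab}\Big)|\bp\setminus a\rangle .
\end{equation}
Multiply by $\wt_t(\bp)$. For fixed $a$, $b$ and $\bp\setminus a$, the sum over $\bp$ is evaluated by Lemma \ref{insert}. This gives \eqref{eBeq} for generic $t$, and hence on $\Omega$.
\end{proof}

\subsection{The determinant formula}
For $t,u\in\Omega$, with $u_{\hat s}=z_s$, define the $l\times l$ matrix $M(t,u)$ by
$$M_{ab}=-\frac{w_{ab}}{(t_a-t_b)(u_a-u_b)}\quad(a\ne b),\qquad
M_{aa}=\sum_{b\in(\cA\setminus a)\cup\cM}\frac{w_{ab}}{(t_a-t_b)(u_a-u_b)} .$$
For $\pi\in\Sigma$ we put $(u^\pi)_a=u_{\pi(a)}$.

\begin{thm}\label{detthm}
For every generalized Cartan matrix and all $t,u\in\Omega$,
$$S(B(t),B(u))=\sum_{\pi\in\Sigma}\det M(t,u^\pi).$$
\end{thm}

\begin{proof}
We first show that, for two paths $\bp,\bq$ on $\cA$,
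\begin{equation}\label{gram}
S(|\bp\rangle,|\bq\rangle)=\sum_{\pi\in\Sigma}\ \prod_{a\in\cA}\ \sum_{\substack{b\prec_\bp a\\ \pi(b)\prec_\bq\pi(a)}}w_{ab}.
\end{equation}
Suppose that $\pi$ sends some label on the $s$-th strand of $\bp$ to a different strand of $\bq$. For the first such label $a$ on that strand, the inner sum is empty. So only strand-preserving $\pi$ contribute. Both sides then factor over the strands, and we may assume $n=1$.

Let $a$ be the last label of $\bp$, and move $f_a$ to the other side of $S$. By \eqref{epath}, we must choose a label $a'$ of $\bq$ with the color of $a$, and delete it with the coefficient $\sum_{b'\prec_\bq a'}w_{a'b'}$. All other entries of $\bp$ precede $a$. So this coefficient is the factor of $a$ in \eqref{gram} for any $\pi$ with $\pi(a)=a'$. The label $a$ precedes nothing in $\bp$, so it does not occur in the other factors. After relabeling, \eqref{gram} follows by induction on $l$.

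Now expand the product in \eqref{gram}, by choosing one term $b=\varphi(a)$ for each $a$. The resulting maps $\varphi$ are the forests compatible with both $\bp$ and $\pi^{-1}(\bq)$. Multiply by $\wt_t(\bp)\wt_u(\bq)$, and note that $\wt_u(\bq)=\wt_{u^\pi}(\pi^{-1}(\bq))$. For fixed $\pi$ and $\varphi$, the sums over $\bp$ and $\bq$ are independent. Lemma \ref{forest} gives, for generic $t$ and $u$,
$$S(B(t),B(u))=\sum_{\pi\in\Sigma}\ \sum_\varphi\ \prod_{a\in\cA}\frac{w_{a\varphi(a)}}{(t_a-t_{\varphi(a)})(u^\pi_a-u^\pi_{\varphi(a)})} .$$
The directed matrix-tree theorem \cite{Ch} states that, for arbitrary numbers $k_{ab}$, the sum $\sum_\varphi\prod_ak_{a\varphi(a)}$ over forests is the determinant of the matrix with off-diagonal entries $-k_{ab}$ and diagonal entries $\sum_{b\in(\cA\setminus a)\cup\cM}k_{ab}$. So the inner sum is $\det M(t,u^\pi)$. The identity extends to $\Omega\times\Omega$ by continuity.
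\end{proof}

\begin{cor}\label{orth}
Let $t$ and $u$ be solutions. Then $S(B(t),B(u))$ equals $J(t)$ if they lie in the same $\Sigma$-orbit, and is zero otherwise.
\end{cor}

\begin{proof}
Since $t_b-u_b=0$ for $b\in\cM$, we have
\begin{align*}
\sum_{b\in\cA}M_{ab}(t,u)(t_b-u_b)
&=\sum_{b\in(\cA\setminus a)\cup\cM}w_{ab}\,\frac{(t_a-t_b)-(u_a-u_b)}{(t_a-t_b)(u_a-u_b)}\\
&=F_a(u)-F_a(t).
\end{align*}
Each $u^\pi$ is a solution. So $t-u^\pi$ is a null vector of $M(t,u^\pi)$, and the determinant vanishes unless $u^\pi=t$. This last equality holds for at most one $\pi$. Finally, $M(t,t)=(-\partial F_a/\partial t_b)$.
\end{proof}

\begin{cor}\label{crit}
Let the $z_s$ and $\chi$ be real, and let $t$ be a solution with $B(t)\ne0$. Then $t$ is self-conjugate and $J(t)>0$.
\end{cor}

\begin{proof}
The point $\bar t$ is also a solution, and $B(\bar t)=\overline{B(t)}$. Proposition \ref{pos} gives $S(B(t),B(\bar t))>0$. Now apply Corollary \ref{orth}.
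\end{proof}

\section{Reality for a regular twist}

It remains to show that Bethe vectors do not vanish. Applying $e_i$ to $B(t)$ removes labels, and the remaining $t_a$ no longer satisfy the Bethe equations. We record the effect of the removed labels by elements of $\n_-$.

\subsection{Lie elements}
For a word $\sigma=(a_1,\dots,a_k)$ in distinct labels, put
$$f_\sigma=f_{a_k}\cdots f_{a_1}\in U(\n_-),\qquad \wt^\circ_t(\sigma)=\prod_{j=2}^k\frac1{t_{a_j}-t_{a_{j-1}}} .$$
For non-empty $T\subset\cA$, let $X_T=\sum_\sigma\wt_t^\circ(\sigma)f_\sigma$, summed over all orderings $\sigma$ of $T$. In particular $X_{\{a\}}=f_a$.

\begin{lemma}\label{lie}
The function $X_T$ is regular on $\Omega$ and takes values in $\n_-$. If $|T|\ge2$, then
\begin{equation}\label{eX}
[e_i,X_T]=\sum_{a\in T,\ c(a)=i}\ \Big(\sum_{b\in T\setminus a}\frac{w_{ab}}{t_a-t_b}\Big)X_{T\setminus a}.
\end{equation}
\end{lemma}

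\begin{proof}
Regularity is proved as in Lemma \ref{eB}, so we may take $t$ generic. Let $\sigma',\sigma''$ be disjoint non-empty words. Apply Lemma \ref{forest}, with a single marked point $z$, to the forest formed by the two chains $\sigma'$ and $\sigma''$ attached to $z$. It gives
$$\sum_\sigma\frac{\wt_t^\circ(\sigma)}{t_{\sigma_1}-z}=\frac{\wt^\circ_t(\sigma')\,\wt^\circ_t(\sigma'')}{(t_{\sigma'_1}-z)(t_{\sigma''_1}-z)},$$
where $\sigma$ runs over the shuffles of $\sigma'$ and $\sigma''$. Multiplying by $z$ and letting $z\to\infty$, we get $\sum_\sigma\wt^\circ_t(\sigma)=0$. This sum is the coefficient of $f_{\sigma'}\otimes f_{\sigma''}$ in the expansion of the coproduct of $X_T$. Hence $X_T$ is primitive, and so it lies in $\n_-$.

In $U(\g)$ we have
$$[e_i,f_\sigma]=\sum_{a\in T,\ c(a)=i}f_{\sigma\setminus a}\Big(h_i+\sum_{b\ \mathrm{before}\ a}w_{ab}\Big).$$
Multiply by $\wt^\circ_t(\sigma)$, and sum over $\sigma$ with $a$ and $\sigma\setminus a$ fixed. The telescoping sum of Lemma \ref{insert} turns the terms with $w_{ab}$ into the right side of \eqref{eX}. For the term with $h_i$, let $b$ be the first letter of $\sigma\setminus a$. The insertions of $a$ after $b$ contribute the factor $1/(t_a-t_b)$, and the insertion before $b$ contributes $1/(t_b-t_a)$. These cancel.
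\end{proof}

\subsection{Non-vanishing of Bethe vectors}

\begin{thm}\label{nonvan}
If $\chi$ is regular, then $B(t)\ne0$ for every solution $t$.
\end{thm}

\begin{proof}
Fix $t$, and let $W=\bigoplus_{0<\gamma\le\beta}\g_{-\gamma}$. For $\xi\in W^*$ and $R\subset\cA$ put
$$P_R(\xi)=\sum_{\{T_1,\dots,T_k\}}\xi(X_{T_1})\cdots\xi(X_{T_k}),\qquad P_\emptyset=1,$$
where the sum is over the set partitions of $R$. Define a polynomial map $\Theta:W^*\to V$ by
$$\Theta(\xi)=\sum_{R\subset\cA}P_R(\xi)\,B_{\cA\setminus R}(t).$$
Then $\Theta(0)=B(t)$. The map $\Theta$ is not identically zero. Indeed, let $\xi_0$ be equal to $1$ on the generators $f_i\in W$ and to zero on the other root spaces. Then $P_R(\xi_0)=1$ for all $R$, so the component of $\Theta(\xi_0)$ of degree zero is $B_\emptyset\ne0$.

The space $W\oplus\h\oplus\n_+$ is stable under $\operatorname{ad}\n_+$. Extend $\xi$ to a functional $\hat\xi$ on it, equal to $-\chi$ on $\h$ and to zero on $\n_+$. For $e\in\n_+$, the functional $f\mapsto-\hat\xi([e,f])$ vanishes on $\h\oplus\n_+$, and so defines an element $d_e(\xi)\in W^*$. Let $D_e$ be differentiation along the affine vector field $d_e$. These vector fields are restrictions of those of a linear action of $\n_+$, so
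$$[D_e,D_{e'}]=-D_{[e,e']}.$$

We claim that
\begin{equation}\label{equiv}
e\,\Theta=D_e\Theta\qquad(e\in\n_+).
\end{equation}
First let $e=e_i$. By Lemma \ref{lie}, the functional $d_{e_i}(\xi)$ takes the following values:
\begin{align*}
X_{\{a\}}&\mapsto\delta_{i,c(a)}\,\chi_i,\\
X_T&\mapsto-\sum_{a\in T,\ c(a)=i}\ \sum_{b\in T\setminus a}\frac{w_{ab}}{t_a-t_b}\,\xi(X_{T\setminus a})\qquad(|T|\ge2).
\end{align*}
A partition of $R$ is obtained from a partition of $R\setminus a$ by adding $a$, either as a singleton or to one of the blocks. The Leibniz rule therefore gives
\begin{equation}\label{DP}
D_{e_i}P_R=\sum_{a\in R,\ c(a)=i}\Big(\chi_i-\sum_{b\in R\setminus a}\frac{w_{ab}}{t_a-t_b}\Big)P_{R\setminus a}.
\end{equation}
On the other hand, Lemma \ref{eB} and the equations $F_a(t)=0$ give
\begin{equation}\label{eBR}
e_iB_{\cA\setminus R'}=\sum_{a\notin R',\ c(a)=i}\Big(\chi_i-\sum_{b\in R'}\frac{w_{ab}}{t_a-t_b}\Big)B_{\cA\setminus(R'\cup a)}.
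\end{equation}
Multiply \eqref{eBR} by $P_{R'}$, sum over $R'$, and put $R=R'\cup a$. Comparing with \eqref{DP}, we obtain \eqref{equiv} for $e_i$. If \eqref{equiv} holds for $e$ and $e'$, then
$$[e,e']\Theta=(D_{e'}D_e-D_eD_{e'})\Theta=D_{[e,e']}\Theta ,$$
because the action on $V$ commutes with differentiation. This proves the claim.

Suppose now that $B(t)=0$. Then the lowest non-zero homogeneous part $\Theta_k$ of $\Theta$ has degree $k\ge1$. The part of degree $k-1$ of \eqref{equiv} says that the derivative of $\Theta_k$ in the constant direction $d_e(0)$ is zero. For $e\in\g_\gamma$ with $\gamma\le\beta$, the functional $d_e(0)$ equals $f\mapsto\chi([e,f])$ on $\g_{-\gamma}$, and vanishes on the other root spaces of $W$. Since $\chi$ is regular, these directions span $W^*$. So $\Theta_k$ is constant, a contradiction.
\end{proof}

\subsection{The reality theorem}
We can now state the main result.

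\begin{thm}\label{main}
Let $C$ be any generalized Cartan matrix, let $\lambda_1,\dots,\lambda_n$ be dominant integral, and let $z_1,\dots,z_n$ be distinct real numbers. Let $\chi$ be real and regular, for instance $\chi_i>0$ for all $i$. Then:
\begin{enumerate}
\item Every solution $t$ of \eqref{bethe} is self-conjugate and simple, with $J(t)>0$.
\item The Bethe vectors of distinct orbits of solutions are real, non-zero and mutually orthogonal, and $S(B(t),B(t))=J(t)$.
\item There are at most $\dim V_\beta$ orbits of solutions.
\end{enumerate}
\end{thm}

\begin{proof}
Part (1) follows from Theorem \ref{nonvan} and Corollary \ref{crit}. It implies $\overline{B(t)}=B(\bar t)=B(t)$, and the rest of (2) is Corollary \ref{orth}. Orthogonal vectors of non-zero norm are linearly independent, which gives (3).
\end{proof}

The theorem can be stated in the language of the original conjecture, using the Wronskian equations of \cite{MVpop}.

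\begin{cor}
Let $C$ be any generalized Cartan matrix, let $\chi_i>0$, and let $T_i(x)$ be non-zero polynomials with only real roots. Let $y_i(x)$ be monic polynomials with simple roots, and put $U_i=T_i\prod_{j\ne i}y_j^{-C_{ij}}$. Suppose that $y_i$ is prime to $U_i$, and that there are polynomials $\tilde y_i$ with
$$\operatorname{Wr}\big(y_i,\ e^{-\chi_ix}\tilde y_i\big)=e^{-\chi_ix}\,U_i\qquad(i\in I).$$
Then all the $y_i$ have real coefficients.
\end{cor}

\begin{proof}
Choose real points $z_s$ that include all the roots of the $T_i$, and let $\lambda_s(h_i)$ be the order of $T_i$ at $z_s$. The function $e^{-\chi_ix}U_i/y_i^2$ is the derivative of a meromorphic function, so it has no residues. The vanishing of its residue at a root $t_a$ of $y_i$ is the equation $F_a=0$.
\end{proof}

\subsection{Examples}

\begin{example}
The matrix
$$C=\begin{pmatrix}2&-1&-1\\-2&2&-1\\-1&-1&2\end{pmatrix}$$
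is not symmetrizable, since $C_{12}C_{23}C_{31}\ne C_{21}C_{32}C_{13}$. Take one marked point $z_1=-3$, with $\lambda_1=3\omega_1+4\omega_2+2\omega_3$, and take $\chi=(\frac95,1,\frac15)$. Then
$$y_1=x^2+1,\qquad y_2=x+1,\qquad y_3=x+2$$
is a solution. So the individual $t_a$ need not be real.
\end{example}

\begin{example}
The condition that $C_{ij}$ and $C_{ji}$ vanish together cannot be dropped. Take $r=2$, $C_{12}=0$, $C_{21}=-1$, one marked point $z_1=0$ with $\lambda_1=2\omega_1$, and $\chi=(1,2)$. The equations of color $1$ are solved by $y_1=x^2-2x+2$. A single unknown $1+\tau$ of color $2$ must then satisfy $2\tau/(\tau^2+1)=2$, and this equation has two non-real roots.
\end{example}

\begin{example}\label{family}
Some hypothesis on the twist is also needed. For $\g=\mathfrak{sl}_2$, $z_1=0$, $\lambda_1=\omega_1$ and $\chi=0$, the pair $(\tau,-\tau)$ is a solution for every $\tau\in\C^*$. These solutions are not isolated, and their total weight $\lambda_1-\beta$ is not dominant.
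\end{example}

\section{Arbitrary twist}

In this section the $z_s$ are real and $\chi$ is any real twist. The main case of interest is $\chi=0$.

\subsection{Isolated solutions}
We use the following standard facts \cite[Chapter 5, \S\S1--2]{GH}. Let $F$ be a holomorphic map to $\C^l$ with an isolated zero $t^0\in\C^l$. Then $t^0$ has a neighborhood in which the fibers $F^{-1}(\delta)$, for small $\delta$, are finite and non-empty, and tend to $t^0$ as $\delta\to0$. Moreover, the sum of $1/\det dF$ over the fiber, defined at the regular values $\delta$, extends to a holomorphic function near $\delta=0$.

\begin{thm}\label{isolated}
For any generalized Cartan matrix and any real twist, every isolated solution $t^0$ is self-conjugate and simple, with $J(t^0)>0$. There are at most $\dim V_\beta$ orbits of isolated solutions. If $\chi=0$, their number is at most the multiplicity
$$\dim\{v\in V_\beta:\ e_iv=0\ \text{for all}\ i\}.$$
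\end{thm}

\begin{proof}
By Lemma \ref{reg} there are regular real twists $\chi^{(k)}\to\chi$. The solutions for $\chi^{(k)}$ are the points where $F=(F_a)$ takes the value $\delta^{(k)}=(\chi^{(k)}_{c(a)}-\chi_{c(a)})_{a\in\cA}$. By Theorem \ref{main}, they are all self-conjugate with $J>0$. In particular $\delta^{(k)}$ is a regular value.

Choose such solutions $t^{(k)}\to t^0$. Since $\Sigma$ is finite, the limit $t^0$ is self-conjugate. The sum of $1/J$ over the solutions for $\chi^{(k)}$ near $t^0$ stays bounded as $k\to\infty$. All its terms are positive, so $1/J(t^{(k)})$ is bounded. Hence $J(t^0)>0$.

By Corollary \ref{orth}, the Bethe vectors of distinct isolated orbits are orthogonal and have non-zero norm. So they are linearly independent. If $\chi=0$, they are killed by all the $e_i$, by \eqref{eBR} with $R'=\emptyset$.
\end{proof}

Since $V$ is integrable, it follows that at $\chi=0$ there are isolated solutions only if the total weight $\sum_s\lambda_s-\beta$ is dominant.

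\subsection{Large weights}

\begin{thm}\label{large}
Suppose that for every $i\in I$ there is an index $s(i)$ with $\lambda_{s(i)}(h_i)\ge l_i$. Then, for every real twist, all solutions are self-conjugate and simple.
\end{thm}

\begin{proof}
Apply the map $\pr$ of Proposition \ref{pos} to each factor of $V$, with variables $\zeta_i^{(s)}$ in the $s$-th factor. The image of $|\bp\rangle$ depends only on which strand contains each label. Lemma \ref{forest}, for forests $\varphi$ with values in $\cM$, gives
$$\pr^{\otimes n}B(t)=\prod_{a\in\cA}\ \sum_{s=1}^n\frac{\zeta^{(s)}_{c(a)}}{t_a-z_s},$$
where $\zeta_i^{(s)}=0$ if $\lambda_s(h_i)=0$. By hypothesis, the monomial $\prod_i(\zeta_i^{(s(i))})^{l_i}$ is non-zero in the quotient ring. Its coefficient is $\prod_a(t_a-z_{s(c(a))})^{-1}\ne0$. So $B(t)\ne0$, and Corollary \ref{crit} applies.
\end{proof}

\section{The number of solutions at large coupling}

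We now show that the bound of Theorem \ref{main} is attained, for every $\beta$, by matrices that need not be symmetrizable. Fix positive integers $m_{ij}$ $(i\ne j)$ and $m_{i\hat s}$, positive numbers $\kappa_i$, and real points $z_1<\dots<z_n$. For a positive integer $N$ put
\begin{equation}\label{scale}
C_{ij}=-Nm_{ij}\quad(i\ne j),\qquad\lambda_s(h_i)=Nm_{i\hat s},\qquad\chi_i=N\kappa_i .
\end{equation}

\subsection{A real system}
Prescribe an order on the real line for the marked points and for finitely many movable points $u_q$, all to the right of $z_1$. Call the set of such configurations a chamber. Consider the equations
\begin{equation}\label{Phi}
\Phi_q(u):=\sum_{q'\ne q}\frac{k_{qq'}}{u_q-u_{q'}}-\kappa_q=0,
\end{equation}
one for each movable point $q$. Here $q'$ runs over both movable and marked points.

\begin{lemma}\label{chamber}
Suppose that $\kappa_q>0$ and $k_{qq'}\ge0$, and that $k_{qq'}>0$ whenever $q'$ is marked or is a neighbor of $q$. Then \eqref{Phi} has a solution in the chamber, and its Jacobian matrix is invertible there.
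\end{lemma}

\begin{proof}
The Jacobian matrix is strictly diagonally dominant throughout the chamber, because of the terms from the marked points. So it is invertible. If all $k_{qq'}$ equal $1$, a solution is given by the maximum on the chamber of $\sum\log|u_q-u_{q'}|-\sum\kappa_qu_q$, where the first sum is over unordered pairs. Join these coefficients to the given ones by a segment. The solution can be continued along the segment, provided that all solutions stay in a compact part of the chamber.

Suppose that along a sequence of solutions some gap between consecutive points tends to infinity. Its right endpoint $q$ is movable. The terms of $\Phi_q$ from the left tend to zero, and those from the right are non-positive. So $\Phi_q<0$ eventually, a contradiction.

Suppose instead that the smallest gap $\delta$ tends to zero. Pass to a subsequence along which the ratio of each gap to $\delta$ has a limit in $[1,\infty]$. Take a maximal string of at least two consecutive points joined by gaps with finite limit. It contains at most one marked point, so one of its ends $q$ is movable. The terms of $\Phi_q$ from the string all have the same sign, and one of them is of order $1/\delta$. The other terms are $o(1/\delta)$. This is again a contradiction.
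\end{proof}

\subsection{Completeness}

\begin{thm}\label{count}
Fix $\beta$. For the data \eqref{scale} and all large $N$, the number of orbits of solutions is exactly
$$\dim V_\beta=\binom{l+n-1}{n-1}\frac{l!}{l_1!\cdots l_r!},$$
and the Bethe vectors form an orthogonal basis of $V_\beta$.
\end{thm}

\begin{proof}
The right side counts the $n$-tuples of words in the colors with total content $\beta$. The corresponding monomials span $V_\beta$. By Theorem \ref{main}, it is enough to construct a different orbit of solutions for each such tuple.

Place the letters of the $s$-th word, in order, between $z_s$ and $z_{s+1}$, where $z_{n+1}=\infty$. Merge each maximal run of equal letters into one movable point $q$, with color $c(q)$ and multiplicity $k_q$ equal to the length of the run. Set $\kappa_q=\kappa_{c(q)}$ and $k_{q\hat s}=m_{c(q)\hat s}$. For movable $q'$, set $k_{qq'}=k_{q'}m_{c(q)c(q')}$ if the colors differ, and $k_{qq'}=0$ otherwise. Neighboring movable points have different colors, so Lemma \ref{chamber} gives a solution $u$ of \eqref{Phi}. At this solution put
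$$D_q=-\frac{\partial\Phi_q}{\partial u_q}>0,\qquad E_{qq'}=\frac{\partial\Phi_q}{\partial u_{q'}}\quad(q'\ne q\ \text{movable}).$$

Let $\varepsilon=N^{-1/2}$, and look for a solution of the form $t_{q,j}=u_q+\varepsilon\theta_{q,j}$ with $1\le j\le k_q$. Since $\Phi_q(u)=0$, the functions $\varepsilon F_{q,j}$ are holomorphic in $(\theta,\varepsilon)$ near $\varepsilon=0$, as long as the $\theta_{q,j}$ are distinct for each $q$. At $\varepsilon=0$ they equal
\begin{equation}\label{limit}
-D_q\theta_{q,j}+\sum_{q'\ne q}E_{qq'}\langle\theta\rangle_{q'}-\sum_{j'\ne j}\frac2{\theta_{q,j}-\theta_{q,j'}},
\end{equation}
where $\langle\theta\rangle_{q}$ is the mean of the $\theta_{q,j}$.

The zeros $x_j$ of the Hermite polynomial $H_{k_q}$ are real and simple, have mean zero, and satisfy $\sum_{j'\ne j}(x_j-x_{j'})^{-1}=x_j$. So \eqref{limit} vanishes at $\theta_{q,j}=\sqrt{-2/D_q}\;x_j$. Its linearization there sends $\eta$ to
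$$-D_q\eta_{q,j}+\sum_{q'\ne q}E_{qq'}\langle\eta\rangle_{q'}-D_q\sum_{j'\ne j}\frac{\eta_{q,j}-\eta_{q,j'}}{(x_j-x_{j'})^2}.$$
Suppose that this is zero. Averaging over $j$ shows that the vector $(\langle\eta\rangle_q)$ is killed by the Jacobian matrix of $\Phi$, so it vanishes. What remains is, for each $q$, a negative definite operator applied to $(\eta_{q,j})_j$. Hence $\eta=0$.

The implicit function theorem now gives a solution of the Bethe equations for all large $N$. As $N\to\infty$ it tends to the real colored configuration $u$, with its multiplicities, and this configuration determines the tuple of words. So different tuples give different orbits.
\end{proof}

\section{Summary and discussion}

\subsection{Reality}
We have shown that the reality of the Bethe ansatz does not depend on an invariant bilinear form. Orthogonality of Bethe vectors follows from the forest expansion, in which the couplings $w_{ab}$ and $w_{ba}$ play independent roles. The axioms of a generalized Cartan matrix enter mainly through positivity. Positivity is used twice: on the module $V$, and on the root spaces, where it makes every positive twist regular.

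\subsection{The untwisted equations}
For $\chi=0$ our results are complete under the hypothesis of Theorem \ref{large}. In general they cover only the isolated solutions. Example \ref{family} shows that families of non-real solutions occur when the total weight is not dominant. We expect that there are none when it is dominant, but we have not proved this. By Corollary \ref{crit}, it would suffice to show that the Bethe vectors of dominant weight are non-zero. The proof of Theorem \ref{nonvan} does not apply, since all the directions $d_e(0)$ vanish at $\chi=0$.

\subsection{Completeness and Hamiltonians}
The bounds on the number of solutions are not always attained. For the untwisted equations this fails already for $\mathfrak{sl}_3$ \cite{MVcex}, so a general completeness theorem must allow the $t_a$ to collide. In the range of Theorem \ref{count}, the rule $Y_i(x)B(t)=y_i(x)B(t)$ defines commuting operators $Y_i(x)$ on $V_\beta$. They are self-adjoint for real $x$ and have simple joint spectrum. It would be interesting to express them through the action of $\g$ on the factors of $V$, and so obtain explicit Hamiltonians for a non-symmetrizable Gaudin model.

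\end{document}
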